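\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}

\def\bC{{\mathbb C}}
\def\bN{{\mathbb N}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\Qb{\overline{\mathbb Q}}
\def\Nm{{\rm Nm}}
\def\Tr{{\rm Tr}}
\def\dist{{\rm dist}}
\def\hgt{{\rm ht}}

\begin{document}
\title[Solution sets of cubic integer programs]{Singular directions at infinity and the solution sets of cubic integer programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension, the solution sets of a cubic integer program bounded from below are built from linear conditions and from units of cubic extensions of totally real fields. It follows that the universality which makes quartic programs undecidable fails in degree three. We also prove that cubic integer programming is decidable in dimension four.
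\end{abstract}

\maketitle

\section{Introduction}

Let $P\subset\bR^n$ be a rational polyhedron and let $f\in\bQ[x_1,\dots,x_n]$. We call the program $(f,P)$ \emph{bounded} if $f$ is bounded from below on $P\cap\bZ^n$; the polyhedron itself may be unbounded. Its \emph{solution set} at level $c\in\bQ$ is
\[ X=X(f,P,c):=\{x\in P\cap\bZ^n \mid f(x)\le c\}. \]
In degree at most two, the problem ``is $X$ non-empty?'' lies in NP \cite{DDM}. In degree four it is undecidable, because bounded quartic programs are \emph{universal}: by Matiyasevich's theorem \cite{Ma}, every recursively enumerable subset of $\bN$ is the projection of one of their solution sets.\footnote{Write a Diophantine definition as a system of quadratic equations, and take for $f$ the sum of their squares.}

Degree three is the remaining case, and it already has arithmetic content. The minimisers of $x^3+2y^3+4z^3-6xyz$ on $\bN^3\setminus\{0\}$ are the coordinates of the powers of the unit $1+\sqrt[3]2+\sqrt[3]4$.

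Cubic programs can be solved in polynomial time in the plane \cite{DHWZ}, and over polytopes of any fixed dimension \cite{AH}. Del Pia \cite{De} showed that their unboundedness is always witnessed along a single direction, and Ari, Del Pia and Hildebrand \cite{ADH} turned this into an algorithm. In dimension three the problem is NP-complete \cite{We, ADH}. The upper bound rests on the following classification.

\smallskip
\noindent\textbf{Theorem} \cite[Corollary 9.7]{ADH}.
\emph{A feasible bounded cubic program in dimension three either has a minimiser of polynomial encoding length, or its objective is a positive multiple of a cubic Pell form plus a constant, in suitable rational affine coordinates.}
\smallskip

In higher dimensions, \cite{ADH} gives sufficient conditions for short minimisers. To our knowledge, neither a general description of the solution sets nor a decision procedure was available for any $n\ge4$, and it was not known whether cubic programs are universal. We describe here the solution sets for all $n$.

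\begin{definition}\label{d:cell}
A \emph{Pell extension} is a cubic extension $K/k$ of a totally real number field such that every real embedding of $k$ extends to exactly one real embedding of $K$. We write $U(K/k)$ for the group of units of $K$ of relative norm $1$.

A \emph{Pell decomposition} of $f$ on a rational affine subspace $L$ is an identity
\begin{equation}\label{eq:pell}
f_{|L}=a_0+\sum_{j=1}^s\Tr_{k_j/\bQ}\bigl(a_j\,\Nm_{K_j/k_j}\circ\pi_j\bigr),
\end{equation}
where $s\ge0$, the $K_j/k_j$ are Pell extensions, $a_0\in\bQ$, $a_j\in k_j^\times$, and the map $\pi=(\pi_j):L(\bQ)\to K_1\times\dots\times K_s$ is affine and \emph{surjective}. The associated \emph{cell} is
\[ \{x\in P\cap L\cap\bZ^n \mid \pi_j(x)\in U(K_j/k_j)\text{ for all } j\}. \]
\end{definition}

The function $f$ is constant on every cell.

\begin{theorem}[Structure of solution sets]\label{t:main}
Every solution set of a bounded program of degree at most three is a finite union of cells.
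\end{theorem}

Example \ref{ex:all} realises the units of every Pell extension. As a consequence of Theorem \ref{t:main}, four is the least degree in which bounded programs are universal.

\begin{theorem}[No universality]\label{t:univ}
Let $Y\subset\bZ^p$ be the image, under an integral linear map, of a solution set of a bounded program of degree at most three. Then membership in $Y$ is decidable in polynomial time. Moreover, $Y$ is neither the set of squares nor the set of primes.
\end{theorem}

The algorithm of Theorem \ref{t:univ} depends on finitely many constants attached to $Y$, which our proof does not compute. When the program is part of the input, we settle the first open dimension.

\begin{theorem}\label{t:four}
There is an algorithm which, given $f$ of degree at most three, $c\in\bQ$, and a rational polyhedron $P$ whose recession cone has dimension at most four, decides whether $X(f,P,c)$ is empty.
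\end{theorem}

We do not prove decidability in all dimensions. Remark \ref{r:barrier} describes an arithmetic obstacle to this.

The proof runs as follows. In \S\ref{s:loc} we show that a sequence of solutions escaping to infinity follows a flag of algebraic subspaces of the singular locus of the homogenised cubic. In \S\ref{ss:sym} the Subspace Theorem converts this flag into a one-parameter group of symmetries. In \S\ref{ss:galois} and \S\ref{ss:one} we use positivity and Galois conjugation to identify the forms having such symmetries. The conclusion is modelled on Schmidt's description of the solutions of norm form equations \cite{Sc}; here the form is arbitrary and the number fields have to be found. Theorems \ref{t:univ} and \ref{t:four} are proved in \S\ref{s:algo}.

\section{Localisation of the solutions at infinity}\label{s:loc}

In this section and the next one, $(f,P)$ is a bounded program of degree at most three, $n\ge1$, and $C$ is the recession cone of $P$.

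\subsection{Singular directions}
Let $V=\bR^{n+1}$ have coordinates $(x_0,x)$. We identify $\bR^n$ with the hyperplane at infinity $H=\{x_0=0\}$, and we put $\tilde x=(1,x)$. Let $F=x_0^3f(x/x_0)$, let $T$ be the symmetric trilinear form with $T(v,v,v)=F(v)$, and let $Q_d(v):=T(d,v,v)$. Thus
\begin{equation}\label{eq:taylor}
f(z+td)=f(z)+3t\,Q_d(\tilde z)+3t^2\,T(d,d,\tilde z)+t^3F(d).
\end{equation}

A vector $v$ is \emph{singular} if $T(v,v,\cdot)=0$. After adding a constant to $f$ and to $c$, we assume that $0$ is not a complex critical value of $f$. Then every complex singular vector satisfies $x_0=0$.

The \emph{rational hull} of a subspace is the smallest rational subspace containing it. A subspace is \emph{algebraic} if it is defined over $\Qb\subset\bC$. We use the same letter for a subspace and for its extensions of scalars.

The next lemma is a special case of \cite[Proposition 5]{De}.

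\begin{lemma}\label{l:ray}
Let $d\in C$ and $z\in P\cap\bZ^n$. Then $F(d)\ge0$. If $F(d)=0$, then $T(d,d,\tilde z)\ge0$. If $d$ is singular, then $Q_d(\tilde z)\ge0$.
\end{lemma}
\begin{proof}
An inequality of $C$ which is tight at $d$ is tight on the rational hull of $\bR d$. Dirichlet's theorem, applied in this hull, therefore gives integer vectors $v=td+o(1)$ in $C$ with $t\to\infty$. The values $f(z+v)$ are bounded from below, and we apply \eqref{eq:taylor} with $z+o(1)$ in place of $z$.
\end{proof}

\subsection{The flag of an escaping sequence}

\begin{definition}\label{d:esc}
A sequence of real points $x_\nu\in P$ with $f(x_\nu)\le c$ is \emph{escaping} if:
\begin{enumerate}
\item[(E1)] $|\lambda(x_\nu)|\to\infty$ for every non-zero rational linear form $\lambda$;
\item[(E2)] $Q_d(\tilde x_\nu)\ge0$ for every $\nu$ and every singular $d\in C$.
\end{enumerate}
\end{definition}

For integer points, (E2) holds by Lemma \ref{l:ray}. Real points will be needed in \S\ref{ss:four}.

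\begin{proposition}[Localisation]\label{p:loc}
Let $(x_\nu)$ be an escaping sequence. Then $f(x_\nu)$ is bounded along a subsequence, and the real singular vectors form an algebraic subspace $W$ with rational hull $H$. Moreover, there are algebraic subspaces
\[ 0=W_0\subset W_1\subset\dots\subset W_m=W,\qquad N_j:=\{v\in V\mid T(W_j,v,\cdot)=0\}, \]
vectors $d_j\in W_j$, and numbers $t_j=t_j(\nu)$ with $t_{m+1}=1$ and $t_j/t_{j+1}\to\infty$, such that the following hold along this subsequence:
\begin{enumerate}
\item[(a)] $Q_{d_j}$ is positive semidefinite, with kernel $N_j$;
\item[(b)] $\dist(\tilde x_\nu,W_j)=O(t_{j+1})$ for $j\ge0$, and $\dist(\tilde x_\nu,N_j)=O(t_j^{-1/2})$ for $j\ge1$;
\item[(c)] $N:=N_m$ is not contained in $H$, and $A:=N\cap H$ satisfies $T(A,A,H)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
As in \cite{De}, we take a limit direction of the sequence, project along it, and repeat. This gives a subsequence of the form
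\[ x_\nu=t_1d_1+\dots+t_md_m+y_\nu,\qquad y_\nu\to y, \]
with independent $d_j$ and with $t_j$ as in the statement. Let $D_j$ be the span of $d_1,\dots,d_j$, and let $V_j$ be its rational hull. By (E1) we have $V_m=H$.

If $\lambda\ge0$ is one of the rational inequalities defining $C$, then $\lambda(x_\nu)$ is bounded from below. So the first non-zero number among $\lambda(d_1),\lambda(d_2),\dots$ is positive. We may add to $d_j$ any element of $D_{j-1}$, since this changes the $t_i$ by factors $1+o(1)$. Adding successively a large multiple of $d_{j-1}$ and a small generic element of $D_{j-1}$, we arrange that:
\begin{itemize}
\item $d_j$ is an interior point of $C\cap V_j$ in $V_j$;
\item $d_j$ is not singular, unless $T(D_j,D_j,\cdot)=0$.
\end{itemize}
In particular $d_m$ is interior to $C$, and $P\cap\bZ^n$ spans $\bR^n$ affinely.

\smallskip\noindent
\emph{Step 1: $T(D_m,D_m,\cdot)=0$.} Let $j\ge0$ be maximal with $T(D_j,D_j,\cdot)=0$, and put $z_\nu=x_\nu-\sum_{i\le j}t_id_i$. Then
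\begin{equation}\label{eq:sum}
f(x_\nu)=f(z_\nu)+3\sum_{i\le j}t_i\,Q_{d_i}(\tilde x_\nu),
\end{equation}
so $f(z_\nu)\le c$ by (E2). Suppose that $j<m$, and put $d=d_{j+1}$, $t=t_{j+1}$. If $F(d)>0$, then $f(z_\nu)\to\infty$. Hence $F(d)=0$. Since $d$ is not singular, Lemma \ref{l:ray} provides $z\in P\cap\bZ^n$ with $T(d,d,\tilde z)>0$. The vector $v=z_\nu-z=t(d+o(1))$ lies in $C$ for large $\nu$, because of its term $t_md_m$. Thus $F(v)\ge0$, and
\[ f(z_\nu)=F(v)+3T(v,v,\tilde z)+O(t)\ \ge\ 3t^2\bigl(T(d,d,\tilde z)+o(1)\bigr)\to\infty. \]
This contradiction shows that $j=m$ and $z_\nu=y_\nu$. By \eqref{eq:sum} and (E2), $f(x_\nu)$ is bounded and
\begin{equation}\label{eq:small}
Q_{d_i}(\tilde y_\nu)=Q_{d_i}(\tilde x_\nu)=O(1/t_i)\quad\text{for all } i.
\end{equation}

\smallskip\noindent
\emph{Step 2: if $d\in C$ is singular and $T(d,D_m,\cdot)=0$, then $Q_d\ge0$ on $V$.} The function $z\mapsto Q_d(\tilde z)$ is invariant under $D_m$ and non-negative on $P\cap\bZ^n$. Every integer point is moved into $P$ by integer vectors $td_m+o(1)$ with $t$ large. So the function is non-negative on $\bZ^n+D_m$, which is dense in $\bR^n$ by Kronecker's theorem. Homogeneity gives the claim.

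\smallskip\noindent
\emph{Step 3: the subspace $W$.} Let $N=\ker Q_{d_m}$ and $A=N\cap H$. By \eqref{eq:small} we have $\tilde y\in N$. For small $v\in H$ we have $0\le F(d_m+v)=3Q_{d_m}(v)+F(v)$. Taking $v=\epsilon w+\epsilon^2u$ with $w\in A$ and $u\in H$ gives
\[ \epsilon^3F(w)+3\epsilon^4\bigl(Q_{d_m}(u)+T(w,w,u)\bigr)+O(\epsilon^5)\ge0. \]
Hence $F(w)=0$, and then $T(w,w,u)=0$ by scaling $u$. This proves (c).\footnote{This is the third-order condition at a local minimum of a cubic, see \cite{AZ}.}

For $w\in A$ we can now write $T(w,w,\cdot)=q(w)x_0$, with $q$ a quadratic form on $A$. Lemma \ref{l:ray}, applied to $d_m+w$ with $w$ small, shows that $q\ge0$. A real singular vector lies in $H$ and is a zero of $Q_{d_m}$, so it lies in $A$. Therefore the set $W$ of these vectors is the subspace $\ker q$. It is the real solution set of rational equations, hence algebraic. It contains $D_m$, and $T(W,W,\cdot)=0$ by polarisation.

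\smallskip\noindent
\emph{Step 4.} Put $W_j=W\cap V_j\supset D_j$. For small $w\in W_j$, Step 2 applies to both $d_j+w$ and $d_j-w$. Hence $\ker Q_{d_j}\subset\ker Q_w$, which proves (a). Finally, (b) follows from the expression of $x_\nu$ and from \eqref{eq:small}.
\end{proof}

\section{Singular directions at infinity: recognising the norm forms}\label{s:norm}

We shall deduce Theorem \ref{t:main} from the following statement.

\begin{theorem}\label{t:seq}
If $X$ contains an escaping sequence $(x_\nu)$, then $f$ has a Pell decomposition \eqref{eq:pell} on $\bR^n$. Along a subsequence, all conjugates of the numbers $\Nm_{K_j/k_j}(\pi_j(x_\nu))$ are bounded.
\end{theorem}

We fix such a sequence and the data of Proposition \ref{p:loc}. By (E1):
\begin{equation}\label{eq:gen}
\text{a proper rational subspace of $V$ contains only finitely many $\tilde x_\nu$.}
\end{equation}

\subsection{Three classical tools}\label{ss:tools}\

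\smallskip\noindent
\textbf{Components} \cite{Ha}. Let $R=\{v\mid T(v,\cdot,\cdot)=0\}$ be the radical, and choose a rational complement $V'$. A \emph{splitting} of $V'$ is a direct sum decomposition such that $T(u,v,\cdot)=0$ whenever $u$ and $v$ lie in different summands.

The endomorphisms $b$ of $V'$ with $T(bu,v,w)=T(u,bv,w)$ form a commutative algebra defined over $\bQ$, whose idempotents are the projections of the splittings. So $V'$ has a unique finest splitting over $\bC$. We call its summands the \emph{components}. They are algebraic, they are permuted by $G={\rm Gal}(\Qb/\bQ)$, and each one is preserved by any connected group of automorphisms of $(V',T)$. The sum of a $G$-orbit of components is rational, and we call it a \emph{block}.

A vector is singular if and only if all its projections to the components are singular. Each $N_j=\ker Q_{d_j}$ is the sum of $R$ and of its intersections with the components. Statements (a) and (b) of Proposition \ref{p:loc} therefore remain true after projection to a block.

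\smallskip\noindent
\textbf{The Subspace Theorem} \cite{Sc}, \cite[\S7.2]{BG}. \emph{Let $K$ be a number field, $\mu\ge2$ and $\delta>0$. For each $\sigma:K\to\bC$, let $\lambda_{\sigma,1},\dots,\lambda_{\sigma,\mu}$ be independent linear forms with algebraic coefficients, conjugate embeddings carrying conjugate forms. Then the non-zero $\xi\in\mathcal O_K^\mu$ with}
\[ \prod_{\sigma,l}|\lambda_{\sigma,l}(\sigma\xi)|\le\hgt(\xi)^{-\delta} \]
\emph{lie in finitely many proper $K$-subspaces.} Here $\hgt(\xi)\le\prod_\sigma\|\sigma\xi\|$ is the projective height relative to $K$.

\smallskip\noindent
\textbf{Semistability} \cite[\S4]{FW}, \cite[Chapter 1]{DOR}. Consider a rational space $M$ with a finite decreasing filtration $(M^\alpha)_{\alpha\in\bR}$ by algebraic subspaces. Its \emph{degree} is $\sum\alpha\dim(M^\alpha/M^{>\alpha})$, and its \emph{slope} is the degree divided by $\dim M$. Subspaces, quotients, duals and tensor products inherit filtrations. The space is \emph{semistable} if no rational subspace has larger slope, or equivalently if no rational quotient has smaller slope.

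Every $M$ has a rational Harder--Narasimhan flag, whose successive quotients are semistable of decreasing slopes. By the theorem of Faltings and W\"ustholz, \emph{duals and tensor products of semistable spaces are semistable}. Slopes add under tensor products.

\subsection{From the flag to a symmetry}\label{ss:sym}
For an endomorphism $B$, put
\[ (B\cdot T)(u,v,w)=T(Bu,v,w)+T(u,Bv,w)+T(u,v,Bw). \]
We call $B$ a \emph{derivation} if $B\cdot T=0$.

\begin{proposition}\label{p:sym}
Let $M$ be a block with $W\cap M\ne0$. Then $M$ has a component $\Theta$ such that $W\cap\Theta=N\cap\Theta$, and such that some derivation of $\Theta$ acts by $2$ on $W\cap\Theta$ and by $-1$ on $\Theta/(W\cap\Theta)$.
\end{proposition}

\begin{proof}
We project all data to $M$ without changing the notation, and we discard the initial indices for which $W_j=0$. Put $t=t_1$. Along a subsequence, $\log t_j/\log t\to\tau_j$, where $1=\tau_1\ge\dots\ge\tau_m\ge0$. Define
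\[ M^\alpha=\begin{cases} W_j,\quad j=\#\{i\mid\tau_i\ge\alpha\}, & \text{if }\alpha>0,\\
N_j,\quad j=\#\{i\mid\tau_i>-2\alpha\}, & \text{if }\alpha\le0.\end{cases} \]
From the definition of $N_j$ we get
\begin{equation}\label{eq:van}
T(M^\alpha,M^\beta,\cdot)=0\quad\text{if }\alpha>0\text{ and }\beta>-\alpha/2.
\end{equation}
In particular $T(M^\alpha,M^\beta,M^\gamma)=0$ if $\alpha+\beta+\gamma>0$. By Proposition \ref{p:loc}(b), a linear form vanishing on $M^{>\alpha}$ has size at most $t^{\alpha+o(1)}$ at $\tilde x_\nu$.

\smallskip\noindent
\emph{Step 1: $M$ is semistable of slope $0$.} Let $M''\neq0$ be a rational quotient of $M$. The images of the $\tilde x_\nu$ lie in a lattice of $M''$ and have norm $O(t)$. Choose a basis of algebraic linear forms on $M''$ adapted to its filtration. The product of their values is at most $t^{\deg M''+o(1)}$. If $\deg M''<0$, the images lie in finitely many proper subspaces, by the Subspace Theorem over $\bQ$ (trivially so if $\dim M''=1$). This contradicts \eqref{eq:gen}. Hence all Harder--Narasimhan slopes are non-negative.

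Let $M_{(1)}\subset M_{(2)}\subset\cdots$ be the Harder--Narasimhan flag, with quotients ${\rm gr}_i$. Since $M$ has no radical, there is a minimal pair $(i,l)$ with $T(M_{(1)},M_{(i)},M_{(l)})\ne0$. Then $T$ induces a non-zero rational linear form on the semistable space ${\rm gr}_1\otimes{\rm gr}_i\otimes{\rm gr}_l$, and this form vanishes in positive weights. It defines a quotient line of degree $\le0$. So the sum of the three slopes is $\le0$, and the largest slope is $0$.

\smallskip\noindent
\emph{Step 2: a derivation splits the filtration.}\footnote{This is the usual strictness argument. The groups attached to semistable filtered spaces are studied in \cite{Fu}.} The rational map $\varphi:B\mapsto B\cdot T$ from ${\rm End}\,M$ to $(M^*)^{\otimes3}$ respects the filtrations. Both spaces are semistable of slope $0$. So the image of $\varphi$ has degree $\ge0$ for the quotient filtration, and degree $\le0$ for the subspace filtration. The first filtration is contained in the second, hence they coincide.

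Choose any grading which splits $(M^\alpha)$, and let $B_0$ act by $\alpha$ in weight $\alpha$. Then $B_0\cdot T$ vanishes on triples of total weight $\ge0$, so it has positive weight. By the above, $B_0\cdot T=B_1\cdot T$ for some complex $B_1$ which strictly raises the filtration. The derivation $B=B_0-B_1$ is diagonalisable, and its eigenspaces $M_\alpha$ split the filtration.

\smallskip\noindent
\emph{Step 3.} Let $j=\#\{i\mid\tau_i=1\}$, and let $M'$ be the sum of the $M_\alpha$ with $-\frac12<\alpha<1$. Then $M_1=W_j\ne0$ and $M_1\oplus M'=N_j$, so $T(M_1,M',\cdot)=0$.

Suppose that $T(M_{-1/2},M_\alpha,M_\beta)\ne0$ with $M_\alpha\subset M'$. Then $\alpha+\beta=\frac12$. The larger of $\alpha,\beta$ is some $\gamma\in\,]0,1[$, and the other is $\frac12-\gamma>-\gamma/2$. This contradicts \eqref{eq:van}.

Thus $(M_1\oplus M_{-1/2})\oplus M'$ is a splitting. Let $\Theta$ be a component contained in its first summand. It is preserved by $B$, and $\Theta\cap W_j=\Theta\cap N_j$. Since $W_j\subset W\subset N\subset N_j$, the restriction of $2B$ to $\Theta$ has the required properties.
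\end{proof}

\begin{lemma}\label{l:const}
There is a one-dimensional block $M_0$ such that $H$ is the sum of $R$ and of the other blocks. Every block $M\ne M_0$ is the rational hull of $W\cap M$, and satisfies $N\cap M=W\cap M$.
\end{lemma}
\begin{proof}
The complex singular vectors lie in $H$. They span $H$, because the conjugates of $W$ do. So $H$ is the sum of $R$ and of its intersections with the components, and exactly one component $M_0$ is not contained in $H$. It is $G$-stable, hence a block. For every block $M$, the rational hull of $W\cap M$ is $H\cap M$.

If $\dim M_0>1$, then $W\cap M_0\ne0$, and Proposition \ref{p:sym} gives $N\cap M_0\subset H$. Then $N\subset H$, contrary to Proposition \ref{p:loc}(c). Finally, for $M\ne M_0$ we have $N\cap M\subset A$ and $T(A,A,M)=0$. So $N\cap M$ consists of singular vectors.
\end{proof}

\subsection{The Galois conjugates of the singular space}\label{ss:galois}
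We fix a block $M\ne M_0$, and we write $W$ for $W\cap M$ in this subsection. Let $\iota\in G$ be complex conjugation.

\begin{proposition}\label{p:three}
There is a Pell extension $K/k$ such that $M$ is a $K$-vector space whose components correspond to the embeddings of $k$. Each component is the sum $E\oplus E'\oplus\iota E'$ of the three eigenspaces of $K$ above that embedding, where $E$ is its intersection with $W$. The form $T$ vanishes whenever two of its arguments lie in the same eigenspace.
\end{proposition}

\begin{proof}
By Lemma \ref{l:const}, the form $Q_e$ is positive definite on $M/W$ for some $e\in W$. This is an open condition, so we may take $e$ algebraic.

Let $\Omega$ be the finite set of conjugates of $W$. A \emph{reflection at} $\omega\in\Omega$ is an element $g=\sigma\iota\sigma^{-1}$ with $\sigma W=\omega$. We have $T(e,v,\iota v)>0$ for $v\notin W$, and conjugation gives
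\begin{equation}\label{eq:pos}
T(v,gv,\cdot)\ne0\quad\text{for all } v\in M(\Qb)\setminus\omega .
\end{equation}
No component is contained in $\omega$, since $T(\omega,\omega,\cdot)=0$. So \eqref{eq:pos} shows that every reflection preserves every component.

\smallskip\noindent
\emph{Step 1: odd cycles.} An $\iota$-stable conjugate of $W$ is spanned by real singular vectors, so it equals $W$. Hence each reflection has exactly one fixed point in $\Omega$.

Let $g,g'$ be reflections at $\omega\ne\omega'$. Applying $g'$ and $g$ alternately to $\omega$ traces a path, which can only end at the fixed point $\omega'$ of $g'$. So the orbit of $\omega$ under the dihedral group $\langle g,g'\rangle$ contains $\omega'$ and has odd size $r$. We identify it with $\bZ/r$ so that $\omega=0$ and $g$ acts by $i\mapsto-i$. For each $h\in\bZ/r$, the map $i\mapsto2h-i$ is induced by a conjugate of $g$, which is a reflection at $h$.

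In particular, the group $G_0$ generated by all reflections is transitive on $\Omega$. As $G_0$ preserves each component, the stabiliser of $W$ in $G$ is transitive on the components of $M$.

\smallskip\noindent
\emph{Step 2: commuting gradings.} The conditions on the derivation of Proposition \ref{p:sym} are linear equations over $\Qb$, so we may take it algebraic. Transporting it by the stabiliser of $W$, we obtain a derivation $B$ of $M$ acting by $2$ on $W$ and by $-1$ on $M/W$.

Let $\mathbf G$ be the identity component of the automorphism group of $(M,T)$. It preserves $W$, since its Lie algebra is spanned by real derivations and these preserve the real singular vectors. It has a maximal torus $\mathbf T$ defined over $\bQ$, and all maximal tori are conjugate \cite[11.3, 18.2]{Bo}. After conjugating $B$ in $\mathbf G$, we may assume that $B$ lies in the Lie algebra of $\mathbf T$. Then so do all its Galois conjugates, and every $\omega\in\Omega$ is a sum of weight spaces of $\mathbf T$.

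For $S\subset\Omega$, let $M_S$ be the sum of the weight spaces which lie in $\omega$ exactly for $\omega\in S$. We say that $S$ \emph{occurs} if $M_S\ne0$. The empty set does not occur, since the conjugates of $W$ span $M$. Each conjugate of $B$ is a derivation, and therefore
\begin{equation}\label{eq:part}
T(M_S,M_{S'},M_{S''})=0\quad\text{unless } \Omega=S\sqcup S'\sqcup S''.
\end{equation}

\smallskip\noindent
\emph{Step 3: triples.} Let $S$ occur, and let $g$ be a reflection at $\omega$. If $\omega\notin S$, then \eqref{eq:pos} and \eqref{eq:part} give $S\cap gS=\emptyset$.

If $\omega\in S$, we claim that $gS=S$. Take another point $\omega'\in S$ and the cycle $\bZ/r$ of Step 1. By the previous case, $S\cap\bZ/r$ contains the midpoint of any two of its points. It contains $0$, so it is stable under halving. Being finite, it is then stable under doubling, hence under addition. It is thus a subgroup, and $g\omega'=-\omega'\in S$.

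Consider a partition of $\Omega$ into three occurring sets. Every reflection preserves the part containing its fixed point and exchanges the other two. So the partition is a $G_0$-orbit. Since $M$ has no radical, every occurring $S$ belongs to such a partition, and therefore to exactly one.

By \eqref{eq:part}, these partitions define a splitting of $M$. Each component lies in one of its summands and is $\mathbf T$-stable. It is therefore the sum of three pieces, which $G_0$ permutes transitively. Complex conjugation preserves the piece lying in $W$ and exchanges the other two.

Thus $G$ is transitive on all the pieces. Let $K$ be the field of definition of one piece $E$, and $k$ that of its component. Letting $\xi\in K$ act by $\sigma(\xi)$ on $\sigma E$ defines a rational action of $K$ on $M$. The action of $\iota$ just described says that $K/k$ is a Pell extension.
\end{proof}

\subsection{Each block is a line over $K$}\label{ss:one}
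Let $\mu=\dim_KM$, and fix a component $\Theta=E\oplus E'\oplus\iota E'$. The form $Q_{d_j}$ pairs only $E'$ with $\iota E'$, so
\[ N_j\cap\Theta=E\oplus N_j'\oplus\iota N_j' \]
for an algebraic subspace $N_j'\subset E'$. Put
\[ \rho_j=\mu-\dim N_j',\qquad Z_j=\{w\in E\mid T(w,N_j,\cdot)=0\},\qquad \zeta_j=\dim Z_j. \]
The projection of $W_j$ to $\Theta$ lies in $Z_j$. We have $\zeta_0=\rho_0=0$ and $\zeta_m=\rho_m=\mu$.

\begin{lemma}\label{l:face}
One has $\zeta_j\le\rho_j$, and the inequality is strict if $0<\rho_j<\mu$.
\end{lemma}
\begin{proof}
We drop the index $j$. Let $g$ be a reflection at a conjugate of $W$ containing $\iota E'$. It exchanges $E$ and $E'$, and it preserves $\iota E'$. By \eqref{eq:pos} we have $gZ\cap N'=0$, whence $\zeta\le\rho$.

Suppose that $\zeta=\rho$. Then
\[ E=Z\oplus gN',\qquad E'=gZ\oplus N',\qquad \iota E'=\iota gZ\oplus\iota N'. \]
By the definition of $Z$, and after applying $g$, the form $T$ vanishes when two of its arguments lie in one of the pairs
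\[ (Z,N'),\quad (Z,\iota N'),\quad (gZ,gN'),\quad (gZ,g\iota N'). \]
Let $d\in Z$ be the projection of $d_j$. For $v\in g\iota N'\subset\iota E'$, the first and the last pair give $T(d,E',v)=0$. This means that $v\in\iota N'$. So $g\iota N'=\iota N'$, and conjugating the last pair by $\iota$ gives $T(\iota gZ,N',\cdot)=0$.

These relations show that $(Z\oplus gZ\oplus\iota gZ)\oplus(gN'\oplus N'\oplus\iota N')$ is a splitting of $\Theta$. As $\Theta$ is a component, $\rho$ equals $0$ or $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:seq}]
Let $w_\nu\in E$ and $z_\nu\in E'$ be the projections of $\tilde x_\nu$. Let $a$ be the first index with $\rho_a>0$, and $b$ the first index with $\rho_b=\mu$. Then $Z_{a-1}=0$ and $N_b'=0$, so Proposition \ref{p:loc}(b) gives
\begin{equation}\label{eq:norm}
\|w_\nu\|\,\|z_\nu\|^2=O(t_a/t_b).
\end{equation}
Choose a basis of real algebraic linear forms on $E$ adapted to the flag $(Z_j)$. Choose a basis of algebraic forms on $E'$ adapted to $(N_j')$, and take the conjugate basis on $\iota E'$. By Proposition \ref{p:loc}(b) and Lemma \ref{l:face}, the product of these $3\mu$ forms at $\tilde x_\nu$ is bounded by a constant times
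\begin{equation}\label{eq:prod}
\prod_{j=1}^m t_j^{(\zeta_j-\zeta_{j-1})-(\rho_j-\rho_{j-1})}=\prod_{j=1}^{m-1}(t_j/t_{j+1})^{\zeta_j-\rho_j}\le t_b/t_a .
\end{equation}

Identify $M$ with $K^\mu$ so that the projections $\xi_\nu$ of the $\tilde x_\nu$ are integral. They are non-zero for large $\nu$, by \eqref{eq:gen}. Multiplying \eqref{eq:norm} and \eqref{eq:prod} over all components, we obtain
\[ \prod_{\sigma,l}|\lambda_{\sigma,l}(\sigma\xi_\nu)|=O\bigl(\hgt(\xi_\nu)^{-1}\bigr). \]
If $\mu\ge2$, the $\xi_\nu$ lie in finitely many proper subspaces. This follows from the Subspace Theorem for those of large height, and from Northcott's theorem for the others. It contradicts \eqref{eq:gen}, so $\mu=1$.

On each component, $F$ is now a non-zero multiple of the product of the three coordinates. By Galois equivariance, $F_{|M}=\Tr_{k/\bQ}(a_M\Nm_{K/k})$ with $a_M\in k^\times$. Moreover $a=b$ in \eqref{eq:norm}, so all conjugates of $\Nm_{K/k}(\xi_\nu)$ are bounded.

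Let $\pi_j(x)$ be the projections of $\tilde x$ to the blocks other than $M_0$. By Lemma \ref{l:const}, the map $\pi$ is surjective and $M_0$ contributes a constant to $f$. This is \eqref{eq:pell}.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:main}}
There are countably many cells. Let $X_1,X_2,\dots$ be those contained in $X$; they include all single points of $X$. If finitely many of them do not cover $X$, choose $x_\nu\in X\setminus(X_1\cup\dots\cup X_\nu)$.

Pass to a subsequence lying in a rational affine subspace $L$ of least possible dimension. This dimension is positive. In coordinates of the lattice $L\cap\bZ^n$, every non-zero rational linear form takes each value only finitely often on the subsequence, which is therefore escaping.

Theorem \ref{t:seq} gives a Pell decomposition on $L$. The norms $\Nm_{K_j/k_j}(\pi_j(x_\nu))$ have bounded conjugates and bounded denominators, and they are non-zero for large $\nu$. So we may assume that they are constant, and then that the fractional ideals $(\pi_j(x_\nu))$ are constant. We divide $\pi_j$ by its value at one term of the subsequence, and we adjust $a_j$. All terms now lie in a single cell. Since $f$ is constant on it, this cell is one of the $X_i$, a contradiction. \qed

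\begin{example}\label{ex:all}
Let $K/k$ be any Pell extension, $r=[k:\bQ]$, and $f=\Tr_{k/\bQ}\Nm_{K/k}$ on $\mathcal O_K\simeq\bZ^{3r}$. Let $d\in K\otimes\bR$ equal $1$ at the real places and $0$ at the others. Let $C$ be a narrow rational cone with $d$ in its interior, and let $P=\{x\in C\mid\Tr_{K/\bQ}x\ge1\}$.

At an integer point of $P$, the relative norm is a totally positive algebraic integer. The inequality of the means gives $f\ge r$, with equality exactly on $U(K/k)\cap P$. This set is infinite. Indeed, by Dirichlet's unit theorem, the logarithms at the real places of the totally positive elements of $U(K/k)$ form a lattice in $\bR^r$. This lattice has points arbitrarily far along the positive diagonal and arbitrarily close to it.
\end{example}

\section{The decision procedures}\label{s:algo}

\subsection{Algorithm for a fixed program with parameters}
We prove Theorem \ref{t:univ}. The method is to separate large units from small ones, as is done for powers of integers in \cite{KLNOW}.

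By Theorem \ref{t:main} and by quantifier elimination in Presburger arithmetic, $Y$ is a finite union of sets of the following form. The vector $b$ lies in a given class modulo $q$, and there are units $\varepsilon_j\in U(K_j/k_j)$, in given classes modulo $q$, such that
\begin{equation}\label{eq:sys}
\sum_{j=1}^s\lambda_{ij}(\varepsilon_j)\le\ell_i(b)\quad\text{for all } i.
\end{equation}
Here the $\lambda_{ij}$ are integral linear forms on $\mathcal O_{K_j}$, and the $\ell_i$ are integral affine functions. It suffices to treat one such set. Let $|\varepsilon|$ be the largest modulus of a conjugate of $\varepsilon$.

\begin{lemma}\label{l:gap}
There is $\kappa\ge1$ with the following property. If $I\subset\{1,\dots,s\}$ and the integer $h=\sum_{j\in I}\lambda_{ij}(\varepsilon_j)$ is non-zero, then $\min_{j\in I}|\varepsilon_j|\le(2|h|)^\kappa$.
\end{lemma}
\begin{proof}
We use Evertse's theorem \cite[Theorem 1]{Ev}. Fix a number field, a finite set $S$ of places containing the infinite ones, and an integer $r$. Then only finitely many projective points $u=(u_0:\dots:u_r)$ have $S$-integral coordinates with sum zero, with no vanishing proper subsum, and with $\prod_{v\in S}\prod_l\|u_l\|_v\le \mathcal H(u)^{1/2}$. Here $\mathcal H$ is the absolute height.

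Write each $\lambda_{ij}$ as a trace. Then $h$ is a sum of fixed multiples of conjugates of the $\varepsilon_j$, and the non-zero terms are $S$-units for a fixed $S$. Let $u_1+\dots+u_r$ be a minimal subsum equal to $h$, and put $u_0=-h$. The double product is at most $|h|$, so $\mathcal H(u)=O(h^2)$. Hence $\mathcal H(u_1)=O(|h|^3)$, which gives the claim.
\end{proof}

The \emph{type} of a tuple $(\varepsilon_j)_{j\in I}$ in the prescribed classes consists of $I$ and of the signs of the sums $\sum_{j\in I}\lambda_{ij}(\varepsilon_j)$. A type is \emph{persistent} if $I=\emptyset$, or if it is realised with $\min_{j\in I}|\varepsilon_j|$ arbitrarily large.

To a persistent type without positive signs we attach a \emph{reduced system} in the unknowns $(\varepsilon_j)_{j\notin I}$. It keeps their congruences and the inequalities \eqref{eq:sys} of sign zero, with the terms $j\in I$ deleted. By Lemma \ref{l:gap}, every solution of a reduced system extends to a solution of \eqref{eq:sys}.

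Conversely, take a solution of \eqref{eq:sys}. Put $B_0=B+\|b\|$ and $B_{l+1}=B_l^{3\kappa}$, where $B$ is a large constant independent of $b$. For some $l\le s$, no $|\varepsilon_j|$ lies in $]B_l,B_{l+1}]$. Let $I=\{j\mid|\varepsilon_j|>B_{l+1}\}$. There are finitely many types, so the type of $(\varepsilon_j)_{j\in I}$ is persistent if $B$ is large enough. Its non-zero sums have modulus larger than $B_l^3/2$, while the other terms of \eqref{eq:sys} are $O(B_l)$. So the type has no positive sign, and the remaining units solve its reduced system.

The algorithm tests the finitely many reduced systems on all units with $|\varepsilon_j|\le B_s$. These units have exponents $O(\log B_0)$ with respect to fixed generators, so the running time is polynomial.

Finally, let $p=1$. For fixed units, the integers $b$ satisfying a reduced system form an arithmetic progression of difference $q$. So either $Y$ contains arbitrarily long progressions of one fixed difference, or $\#(Y\cap[-y,y])=(\log y)^{O(1)}$. The squares and the primes have neither property. \qed

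\subsection{Algorithm in dimension four}\label{ss:four}
In low dimension the Subspace Theorem can be avoided, and real escaping sequences suffice.

\begin{lemma}\label{l:four}
Let $(f,P)$ be bounded, let $1\le n\le4$, and let $(x_\nu)$ be a real escaping sequence. Then either $f$ is constant, or $f=a_0+a\,\Nm_{K/\bQ}\circ\pi$ is a Pell decomposition with $K$ a complex cubic field. In the second case $|\pi(x_\nu)|\to\infty$ along a subsequence, at the real place of $K$.
\end{lemma}
\begin{proof}
We use Proposition \ref{p:loc} and work modulo the radical $R$. If $H=0$, then $f$ is constant. Otherwise $A\supset W\ne0$. The space $A$ is the real singular locus of $F_{|H}$, so it is algebraic and it is its only real conjugate.

It contains no non-zero rational vector $v$. Indeed, $T(W,v,\cdot)=0$ implies $T(H,v,\cdot)=0$, by passing to the rational hull. Then $v\in W$, so $T(N,v,\cdot)=0$. Since $N+H=V$, the vector $v$ lies in the radical.

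Let $A'\ne A$ be a conjugate. Its image in $H/A$ is isotropic for the definite form $Q_{d_m}$, so it meets its complex conjugate trivially. Hence
\[ \dim A+2\dim\bigl(A'/(A\cap A')\bigr)\le\dim H\le4. \]
If $\dim A=2$, the conjugates of $A$ are planes which meet pairwise in lines and span a four-dimensional space. They then share a line, which is rational; this is impossible. So $A=W$ is a line.

Its conjugates are ordinary double points of $\{F_{|H}=0\}$. They span $H$, and their number is odd. A cubic surface has at most four isolated singular points, so $\dim H=3$.

In coordinates $w,z,\bar z$ dual to $A,A',\iota A'$, the form $F_{|H}$ is a non-zero multiple of $wz\bar z$. So $A$ has exactly three conjugates. This identifies $H$ with a complex cubic field $K$, and $F_{|H}$ with $a\,\Nm_{K/\bQ}$.

Since $T(W,W,\cdot)=0$, the polynomial $f$ has degree at most one in each of $w,z,\bar z$. A unique translation, which is therefore rational, removes its quadratic part. We get
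\[ f=a_0+a\,\Nm_{K/\bQ}(\pi)+\Tr_{K/\bQ}(\gamma\pi),\qquad\gamma\in K. \]
The function $\partial f/\partial w=a|z|^2+\gamma$ is proportional to $Q_{d_m}(\tilde x)$. So it has a zero and does not change sign, which forces $\gamma=0$. Finally, $z(x_\nu)$ is bounded by Proposition \ref{p:loc}(b), and (E1) gives $|w(x_\nu)|\to\infty$.
\end{proof}

A \emph{test set} is a semialgebraic set of one of the following two kinds, where $L$ is a rational affine subspace:
\begin{itemize}
\item $\{x\in P\cap L\mid f(x)\le c\}$, where $f_{|L}$ is constant;
\item $\{x\in P\cap L\mid c'\le f(x)\le c,\ |\pi(x)|\ge1\}$, where $c'\in\bZ$ and $f_{|L}=a_0+a\,\Nm_{K/\bQ}\circ\pi$ as in Lemma \ref{l:four}.
\end{itemize}

One can decide whether a test set contains an integer point. For the first kind this is integer linear programming. For the second kind, $\pi(x)$ must equal $\beta\varepsilon^l$ with $l\ge0$, where $\varepsilon>1$ is the fundamental unit of $K$ and $\beta$ runs over a computable finite set. The condition $\beta\varepsilon^l\in\pi(P\cap L\cap\bZ^n)$ is a computable Boolean combination of congruences and of inequalities $\Tr(\gamma\varepsilon^l)\le h$. The congruences are periodic in $l$. The other conjugates of $\varepsilon$ have modulus less than $1$, so each inequality has a constant truth value from a computable index on.

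\begin{proof}[Proof of Theorem \ref{t:four}]
The polyhedron $P$ meets only finitely many integer translates of the span of $C$, and these can be listed. So we may assume that $n\le4$. In fixed dimension one can decide whether $(f,P)$ is bounded \cite[Theorem 1.2]{ADH}. If it is not, then $X\ne\emptyset$.

Suppose that it is bounded. Every point of $X$ then satisfies the following semialgebraic conditions, which can be enumerated effectively:
\begin{enumerate}
\item[(i)] $\lambda(x)\notin\,]h,h+1[$, for each integral linear form $\lambda$ and each $h\in\bZ$;
\item[(ii)] if $x\in L$, then $x$ satisfies the inequalities (E2) for the program $(f_{|L},P\cap L)$, for each rational affine subspace $L$ meeting $\bZ^n$;
\item[(iii)] $x\notin\Sigma$, for each test set $\Sigma$ without integer points.
\end{enumerate}
We run two searches in parallel. The first one looks for a point of $X$. The second one uses Tarski's algorithm to look for a $\nu$ such that no real $x\in P$ with $f(x)\le c$ satisfies the first $\nu$ conditions; this certifies that $X=\emptyset$. It remains to show that one of the searches stops.

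Suppose that $X=\emptyset$, and that a real point $x_\nu$ as above exists for every $\nu$. Pass to a subsequence lying in a rational affine subspace $L$ of least dimension. By (i), every integral form which is constant on $L$ has an integer value there, so $L$ meets $\bZ^n$. In particular $\dim L>0$, because $X=\emptyset$.

By (i) again, an integral form which is bounded on a subsequence is constant on a further subsequence, and hence on $L$. Together with (ii), this shows that a tail of the sequence is escaping for $(f_{|L},P\cap L)$. By Proposition \ref{p:loc} and Lemma \ref{l:four}, infinitely many $x_\nu$ lie in one test set. This set has no integer point, since $X=\emptyset$. That contradicts (iii).
\end{proof}

\begin{remark}\label{r:barrier}
Add three programs of Example \ref{ex:all} with $k=\bQ$, in nine separate variables, and impose one linear equation. Deciding whether the level $3$ is reached amounts to solving an equation $u_i+v_j+w_l=h$ in three linear recurrence sequences, whose dominant roots may be multiplicatively independent. We know of no algorithm for such equations; compare \cite{KLNOW}, where powers of two bases are treated. An extension of Theorem \ref{t:four} to all dimensions would provide one.
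\end{remark}

\end{document}
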